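\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\oM{{\overline{\mathcal{M}}}}
\def\T{\mathcal{T}}
\def\oT{\overline{\mathcal{T}}}
\def\cL{\mathcal{L}}
\def\A{\mathcal{A}}
\def\tA{\widetilde{\mathcal{A}}}
\def\G{\mathcal{G}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\m{\mathfrak{m}}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\str}{str}

\title{Hodge field theory in all genera and the $1/12$-axiom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Losev, Shadrin, and Shneiberg proved that the correlators of a cyclic Hodge algebra satisfy all tautological relations. We construct a cohomological field theory in all genera, with values in Chow rings, under weaker hypotheses: the BV structure is given only up to homotopy, and the Hodge decomposition is replaced by Hodge-to-de Rham degeneration.

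We prove that a cyclic dGBV algebra extends to logarithmic Zwiebach invariants if and only if it satisfies the $1/12$-axiom. These invariants are vertex-like, so a logarithmic form of the conjecture of the same authors holds. We also show that without the $1/12$-axiom the Barannikov-Kontsevich solution of the WDVV equation may have no extension to genus one at all.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the passage from a finite-dimensional Batalin-Vilkovisky algebra to a field theory in all genera, and about the hypotheses that this passage needs.

Barannikov and Kontsevich~\cite{bk} attached a solution of the WDVV equation to a dGBV algebra with an integral and a Hodge decomposition. Losev and Shadrin~\cite{ls} extended it to genus one under an additional identity for traces, the $1/12$-axiom. Losev, Shadrin, and Shneiberg~\cite{lss} then defined descendant correlators in all genera and proved that they satisfy every tautological relation. Their definition was guided by a conjecture: there should exist vertex-like Zwiebach invariants, a system of differential forms from which such correlators are induced. They also pointed out that their algebraic axioms might be too weak to produce these forms.

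Shadrin~\cite{sh} explained the theorem of~\cite{lss} by means of the Givental group. Dotsenko, Shadrin, and Vallette~\cite{dsv} extended this explanation to commutative homotopy BV algebras with Hodge-to-de Rham degeneration. They treated genera $0$ and $1$ in cohomology and left the higher genera open. See~\cite{kms,wen} for further results in genus $0$.

Our main theorem covers homotopy BV algebras in all genera and holds in the Chow ring. The use of the Givental group in its proof is taken from~\cite{sh,dsv}. What we add is an induction over the boundary in low genus, and the observation that the local structure of the algebra removes all conditions in genus $g\geq 2$.

Next, we construct the Zwiebach invariants themselves, allowing logarithmic poles along the boundary. The $1/12$-axiom turns out to be necessary and sufficient for this, and no Hodge property is needed. In genus zero, the relation between BV algebras and framed curves is due to Getzler~\cite{get}, and logarithmic models appear in~\cite{vai,dpp}. In higher genus we recover the forms from their iterated residues, as in~\cite{bd}, and use the Deligne splitting to make them unique. Our forms satisfy the gluing axioms exactly. For lifts of cohomological field theories to forms on $\oM_{g,n}$ that glue up to homotopy, see~\cite{ct}.

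One would like to remove the $1/12$-axiom from the main theorem, perhaps after correcting the formulas in positive genus. We prove that this is impossible, even in the presence of a Hodge decomposition. Singular genus one potentials are known for generically semisimple Frobenius manifolds~\cite{str}. The point of our example is that it comes from a finite-dimensional dGBV algebra.

\subsection{Organization of the paper}
Sections~\ref{s-cohft}--\ref{s-zw} contain the definitions, and Section~\ref{s-res} contains the three theorems. In Section~\ref{s-ml} we prove the lemma on which they rest. Each of the remaining sections proves one theorem.

\section{Cohomological field theories}\label{s-cohft}

In this section we fix conventions and state the facts about moduli of curves that we use.

\subsection{Conventions}
Our algebras are finite-dimensional and $\Z_2$-graded over $\C$. Scalar products are even, supersymmetric, and non-degenerate. To account for Koszul signs, we extend scalars to a Grassmann algebra and multiply odd vectors and operators by odd parameters. Multilinear identities are then written for even arguments.

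We denote by $A^*$ the adjoint of an operator $A$, by $[\Id]$ the bivector inverse to the scalar product, and by $[A]$ the bivector $(A\otimes\Id)[\Id]$. An element of an algebra is identified with the operator of multiplication by it, and $v_I=\prod_{i\in I}v_i$.

\subsection{Definition}
Let $H$ be a space with a scalar product and an even vector $1$. A \emph{cohomological field theory} (CohFT) is a system of even maps
\[
\Omega_{g,n}\colon H^{\otimes n}\to CH^*(\oM_{g,n})\otimes\C,\qquad 2g-2+n>0,
\]
with the following properties. The maps are equivariant under permutations. The pull-back by a gluing map is obtained by inserting $[\Id]$ at the node. The pull-back by a forgetful map is obtained by inserting $1$. Finally, $\Omega_{0,3}(v,w,1)=(v,w)$.

The correlators $\int\Omega_{g,n}(v_1,\dots,v_n)\prod\psi_i^{a_i}$ of a CohFT satisfy the string and dilaton equations and all equations that come from tautological relations~\cite[Section~2]{lss}.

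\subsection{Givental action}
We call an even series $S(z)\in\mathrm{End}(H)[[z]]$ \emph{symplectic} if $S^*(-z)S(z)=\Id$ and $S(z)1=1$. Define $(\Omega S)_{g,n}$ as a sum over stable graphs $\Gamma$. Put $\Omega$ at the vertices, $S(\psi_i)v_i$ at the legs, and
\begin{equation}\label{edge}
\frac{[\Id-S(\psi')S^*(\psi'')]}{\psi'+\psi''}
\end{equation}
at the edges. Then push forward by the gluing map $\xi_\Gamma\colon\oM_\Gamma\to\oM_{g,n}$ and divide by $|\mathrm{Aut}\,\Gamma|$.

If $\Omega$ is a CohFT, then so is $\Omega S$, and $(\Omega S)S'=\Omega(SS')$. This is proved in~\cite[Section~2]{ppz}, where $S=R^{-1}$; a constant $S$ acts by substitution. The proof uses only the excess intersection formula for strata and the pull-back formulas for strata and $\psi$-classes. So it is valid in the Chow ring (cf.~\cite{jan}) and with Grassmann coefficients.

\subsection{Genera zero and one}\label{low}
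For $g\leq1$ the tautological Chow ring of $\oM_{g,n}$ is spanned by the classes of strata and maps isomorphically onto the even cohomology~\cite{keel,pet}. By Poincar\'e duality, a tautological class of degree less than $3g-3+n$ is therefore zero if its pull-backs to all boundary divisors vanish.

\section{Construction of the classes}\label{s-alg}

In this section we describe the algebraic input and the classes associated to it.

\subsection{Cyclic homotopy BV algebras}
Let $H$ be a supercommutative algebra with a unit and an even functional $\int$ such that $(a,b)=\int ab$ is a scalar product. Define $h\in H$ by $\int ha=\str(a)$. The numbers
\[
\omega_{g,n}(v_1,\dots,v_n)=\int h^gv_1\cdots v_n
\]
form a CohFT of degree zero. For an operator $A$ put
\[
\langle v_1,\dots,v_n\rangle_A=[\dots[A,v_1],\dots,v_n](1)=\sum_{I\sqcup J=\{1,\dots,n\}}(-1)^{|I|}v_IA(v_J).
\]
An operator has \emph{order at most $k$} if its $(k+1)$-fold commutators with multiplications vanish.

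A \emph{cyclic homotopy BV algebra} is such an $H$ with an odd series $D(z)=\sum_{k\geq0}D_kz^k$, where $D_k$ has order at most $k+1$ and
\begin{equation}\label{Dax}
D(z)^2=0,\qquad D(z)1=0,\qquad D^*(-z)=-D(z).
\end{equation}
We write $Q=D_0$. The \emph{trace axioms} are
\begin{align}
\str(D_1\circ a)&=\tfrac1{12}\str(D_1(a)),\label{T1}\\
\str\langle a_1,\dots,a_k\rangle_{D_k}&=0,\qquad k\geq2.\label{Tk}
\end{align}
The first one is the $1/12$-axiom. Trace conditions on the higher operators were introduced in~\cite{dsv}.

We call $H$ \emph{degenerate} if $1$ is not $Q$-exact and every $Q$-closed vector is the constant term of a $D(z)$-closed series.

\subsection{Cyclic Hodge algebras}
If $D(z)=Q-zG_-$, we call $H$ a \emph{cyclic dGBV algebra}. In this case~\eqref{Tk} is empty. A \emph{Hodge decomposition} is a decomposition
\[
H=H_0\oplus\bigoplus_\alpha\mathrm{span}(e_\alpha,Qe_\alpha,G_-e_\alpha,QG_-e_\alpha)
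\]
with four-dimensional summands, where $1\in H_0$ and $QH_0=G_-H_0=0$. It defines an operator $G_+$ that kills $H_0$, $e_\alpha$, $G_-e_\alpha$ and sends $Qe_\alpha$ to $e_\alpha$ and $QG_-e_\alpha$ to $G_-e_\alpha$. We require that $G_+^*=G_+$. The operator $P=G_-G_+$ then satisfies
\begin{equation}\label{P}
P^*=P,\qquad P^2=PG_-=G_-P=0,\qquad [Q,P]=-G_-.
\end{equation}
A \emph{cyclic Hodge algebra}~\cite{lss} is a cyclic dGBV algebra with a Hodge decomposition and the $1/12$-axiom. It is clearly degenerate.

\subsection{Splittings}
Let $H$ be degenerate. Choose a graded complement $H_0\ni1$ to $\mathrm{im}\,Q$ in $\ker Q$. The scalar product is non-degenerate on $H_0$, and $H_0^\perp$ is an acyclic subcomplex. Let $\Pi_0$ be the orthogonal projection to $H_0$. Let $G_+$ be a contraction of $H_0^\perp$, extended by zero to $H_0$, so that $[Q,G_+]=\Id-\Pi_0$.

A \emph{splitting} is a symplectic series $S=\Id+O(z)$ with $D(z)S(z)=S(z)Q$. The following lemma is a cyclic and unital version of a result of~\cite{dsv2}.

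\begin{lemma}
A degenerate algebra has a splitting.
\end{lemma}

\begin{proof}
Conjugation by a symplectic series $\Id+O(z)$ preserves~\eqref{Dax} and degeneracy. Suppose that we have brought $D$ to the form $Q+z^kE+O(z^{k+1})$ with $k\geq1$. Then $[Q,E]=0$, $E1=0$, and $E^*=(-1)^{k+1}E$. By degeneracy, $E$ maps closed vectors to exact ones, so $\Pi_0E\Pi_0=0$.

Hence $X=G_+E-\Pi_0EG_+$ satisfies $[Q,X]=E$ and $X1=0$. Also $X^*1=0$, because $\int$ vanishes on $H_0^\perp$ and on $\mathrm{im}\,E$. The operator $X'=\frac12(X+(-1)^{k+1}X^*)$ has the same properties. The series $\exp(z^kX')$ is symplectic, and conjugation by it removes the term $z^kE$. The product of these series over all $k$ converges $z$-adically, and its inverse is a splitting.
\end{proof}

\subsection{The classes}
The \emph{Hodge field theory classes} of a splitting $S$ are
\begin{equation}\label{classes}
\Omega_{g,n}=(\omega S)_{g,n}\big|_{H_0^{\otimes n}}.
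\end{equation}

\section{Logarithmic Zwiebach invariants}\label{s-zw}

In this section we restate the axioms of~\cite[Section~3]{lss} for forms with logarithmic poles.

\subsection{The spaces}
Let $\oT_{g,n}\to\oM_{g,n}$ be the direct sum of the tangent lines at the marked points. Let $\T_{g,n}\subset\oT_{g,n}$ be the locus where the curve is smooth and all $n$ vectors are non-zero. Its complement is a normal crossing divisor. The quotient $\T_{g,n}/\mathbb{R}_{>0}^n$ is the interior of the framed Kimura-Stasheff-Voronov space used in~\cite{lss}.

A \emph{logarithmic form} on a smooth variety or orbifold is a holomorphic form with logarithmic poles on a normal crossing compactification. We write $\theta(q)=\frac1{2\pi i}\,d\log q$.

Near a boundary divisor $q=0$, a logarithmic form on $\T_{g,n}$ can be written as $\alpha+\theta(q)\beta$ with $\alpha$ and $\beta$ regular. Its \emph{specialization} is the form $\alpha|_{q=0}+\theta(q)\beta|_{q=0}$ on the punctured normal bundle. The normal line is the tensor product of the tangent lines at the node. So we can pull the specialization back to $\T_{g-1,n+2}$ or to $\T_{g',n'+1}\times\T_{g'',n''+1}$. We denote the result by $\sigma^*$.

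\subsection{The axioms}
\emph{Logarithmic Zwiebach invariants} of a cyclic dGBV algebra $H$ are logarithmic forms $C_{g,n}$ on $\T_{g,n}$ with values in $(H^{\otimes n})^*$, of mixed degree and even total parity, such that:
\begin{enumerate}
\item[(Z1)] $C_{g,n}$ is equivariant under permutations, and $(d+Q)C_{g,n}=0$;
\item[(Z2)] the pull-back of $C_{g,n}$ to $\C^*\times\T_{g,n}$ under rescaling of the $i$-th vector by $\lambda\in\C^*$ is obtained by applying $\Id+\theta(\lambda)G_-$ to the $i$-th argument;
\item[(Z3)] the pull-back by a forgetful map is obtained by inserting $1$;
\item[(Z4)] $\sigma^*C_{g,n}$ is obtained by inserting $[\Id]$ at the node;
\item[(Z5)] the degree zero part of $C_{0,3}$ is $\int v_1v_2v_3$.
\end{enumerate}

\subsection{Vertex-like invariants}
Hermitian metrics on the tangent lines define Chern connections. The horizontal part of $C_{g,n}$ is then a form on $\mathcal{M}_{g,n}$. We call the invariants \emph{vertex-like} if each component of positive degree of this form has zero integral against every smooth form of type $(p,p)$ on $\oM_{g,n}$. Every tautological class has a representative of this type. So this is the condition of~\cite{lss}, with the choice of representatives made precise.

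\section{Statement of the results}\label{s-res}

\subsection{Cohomological field theory}

\begin{theorem}[Main Theorem]\label{th1}
Let $H$ be a degenerate cyclic homotopy BV algebra that satisfies the trace axioms. For every splitting, the classes~\eqref{classes} form a CohFT on $H_0\cong H(H,Q)$ with values in the tautological Chow rings.

For a cyclic Hodge algebra, $\Id-zG_-G_+$ is a splitting, and the correlators of the corresponding CohFT are those of~\cite{lss}.
\end{theorem}

In particular, this contains the Main Theorem of~\cite{lss}.

\subsection{Zwiebach invariants}

\begin{theorem}\label{th2}
A cyclic dGBV algebra has logarithmic Zwiebach invariants if and only if it satisfies the $1/12$-axiom. They can be chosen canonically, and they are vertex-like. For a cyclic Hodge algebra, the formula of~\cite[Section~3.4]{lss} for the induced correlators gives the Hodge field theory correlators.
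\end{theorem}

\subsection{The $1/12$-axiom cannot be dropped}

\begin{theorem}\label{th3}
For each integer $m\geq0$ there is a cyclic dGBV algebra $H(m)$ with a Hodge decomposition, with $H_0$ even of dimension $8+m$, such that the following are equivalent:
\begin{enumerate}
\item[(a)] $m=40$;
\item[(b)] $H(m)$ satisfies the $1/12$-axiom;
\item[(c)] the Barannikov-Kontsevich potential of $H(m)$ is the genus zero potential of some CohFT;
\item[(d)] Getzler's genus one equation for this potential has a solution in formal power series.
\end{enumerate}
\end{theorem}

\subsubsection{Remark}
We do not claim that the forms in Theorem~\ref{th2} can be chosen smooth up to the boundary. Nor do we claim that the $1/12$-axiom is necessary for the existence of a CohFT for every individual algebra.

\subsubsection{Organization of the proofs}
The Main Lemma says that $D(z)$ fixes $\omega$ under the Givental action. Conjugating by a splitting gives Theorem~\ref{th1}. The degree one part of the lemma is exactly the condition for the existence of logarithmic forms with the residues we need, and this gives Theorem~\ref{th2}. For Theorem~\ref{th3} we show that a change of $m$ forces a logarithmic term in the genus one potential.

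\section{Main Lemma}\label{s-ml}

\subsection{Statement}
Let $\theta$ be an odd parameter. By~\eqref{Dax}, the series $\Id+\theta D(z)$ is symplectic.

\begin{lemma}[Main Lemma]\label{ml}
If a cyclic homotopy BV algebra satisfies the trace axioms, then $\omega(\Id+\theta D)=\omega$. In genus zero this holds without the trace axioms.
\end{lemma}

Write $\omega(\Id+\theta D)=\omega+\delta$. Put $r_k=\theta D_k$ and $E_k=\sum_{i+j=k-1}(\psi')^i(-\psi'')^j$. The edge term~\eqref{edge} equals $-\sum_kE_k[r_k]$. So the degree $k$ part of $\delta_{g,n}(v_1,\dots,v_n)$ is
\begin{align}\label{delta}
\delta^k_{g,n}={}&\sum_i\psi_i^k\int h^gv_1\cdots r_k(v_i)\cdots v_n
-\frac12\,\xi_*(E_k)\str(r_k\circ h^{g-1}v_1\cdots v_n)\\
&-\frac12\sum\xi_*(E_k)\int h^{g'}v_I\,r_k(h^{g''}v_J).\notag
\end{align}
The second term comes from the non-separating node and is absent for $g=0$. The last sum is over ordered stable splittings $g=g'+g''$, $I\sqcup J=\{1,\dots,n\}$, with $\psi'$ on the side of $I$.

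\subsection{Reduction to local algebras}
For an idempotent $e\in H$ we have $(\mathrm{ad}\,e)^3=\mathrm{ad}\,e$, so $e$ commutes with every operator of finite order. Thus $D$, the trace axioms, and~\eqref{delta} split along the decomposition of $H$ into local algebras. We may therefore assume that $H=\C1\oplus\m$ with $\m$ nilpotent.

If $\m=0$, then $D=0$ by parity. Otherwise $\int ha=\str(a)=0$ for all $a\in\m$, which gives
\begin{equation}\label{hm}
h\m=0,\qquad h\in\m,\qquad h^2=0.
\end{equation}

\subsection{Special cases}

\subsubsection{}\label{c0}
Let $g=0$ and $k=n-3$. We use $\int_{\oM_{0,l}}\psi_1^{l-3}=1$ and $r_k^*=(-1)^nr_k$. The integral of~\eqref{delta} is
\[
-\frac12\sum_{I\sqcup J}(-1)^{|J|}\int v_I\,r_k(v_J)=\pm\frac12\int\langle v_1,\dots,v_n\rangle_{r_k}.
\]
Indeed, the terms with $|J|=1$ and those with $|I|=1$ each give half of the first sum in~\eqref{delta}, and the terms with $I$ or $J$ empty vanish. The result is zero because $r_k$ has order at most $n-2$.

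\subsubsection{}\label{c1}
Let $g=n=k=1$. The integral of~\eqref{delta} is $\frac1{24}\str(r_1(v_1))-\frac12\str(r_1\circ v_1)$, which is zero by~\eqref{T1}.

\subsubsection{}\label{c2}
Let $g=1$, $k=n\geq2$, and all $v_i\in\m$. The first sum in~\eqref{delta} vanishes by~\eqref{hm}. The second term has zero integral, because
\[
\int_{\oM_{0,n+2}}E_n=\sum_j(-1)^j\binom{n-1}{j}=0.
\]
In the last sum, the genus one component cannot carry any $v_i$. The remaining terms are multiples of $\str(r_n(v_1\cdots v_n))=\str\langle v_1,\dots,v_n\rangle_{r_n}$, which is zero by~\eqref{Tk}.

\subsubsection{}\label{c3}
Let $g\geq2$, all $v_i\in\m$, and $k$ arbitrary. By~\eqref{hm}, every term of~\eqref{delta} vanishes unless $(g,n)=(2,0)$. In that case the coefficients are multiples of $\str(D_k\circ h)$ and $\int hD_k(h)$. Both vanish, since $h$ is even and $D_k$ is odd.

\subsection{Proof of Main Lemma}
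We use induction on $3g-3+n$. Since $\omega+\delta$ is a CohFT, the induction hypothesis implies that $\delta_{g,n}$ pulls back to zero on all boundary divisors. It also implies that $\delta_{g,n}$ vanishes if some $v_i=1$ and $(g,n-1)$ is stable.

For $g\geq2$ we are left with case~\ref{c3}. For $g\leq1$, Section~\ref{low} shows that only the top degree remains, where it suffices to compute the integral. This was done in~\ref{c0}--\ref{c2}. In genus zero the induction uses only~\ref{c0}. \qed

\section{Proof of Theorem~\ref{th1}}

We have $S(\Id+\theta Q)=(\Id+\theta D)S$. By the Main Lemma,
\[
(\omega S)(\Id+\theta Q)=(\omega(\Id+\theta D))S=\omega S.
\]
So the maps $(\omega S)_{g,n}$ and their tensor products vanish on $Q$-exact tensors. The bivector $[\Id]-[\Pi_0]$ is $Q$-exact, and the vectors of $H_0$ are closed. Hence, for arguments in $H_0$, we can replace $[\Id]$ by $[\Pi_0]$ in the gluing axioms of $\omega S$. This proves that~\eqref{classes} is a CohFT. Its classes are tautological by construction.

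For a cyclic Hodge algebra, \eqref{P} shows that $S=\Id-zP$ is a splitting. It is the identity on $H_0$, and its edge term is $[P]$. Therefore
\begin{equation}\label{strata}
\Omega_{g,n}=\sum_\Gamma\frac{T(\Gamma)}{|\mathrm{Aut}\,\Gamma|}\,\xi_{\Gamma*}1,
\end{equation}
where $T(\Gamma)$ is the contraction with $\omega$ at the vertices and $[G_-G_+]$ at the edges. The integral of~\eqref{strata} against a monomial in the $\psi$-classes is the definition of the correlator in~\cite[Section~4.4]{lss}. \qed

\section{Proof of Theorem~\ref{th2}}

\subsection{Forms of top weight}
We use the following facts of mixed Hodge theory~\cite{del,ps}. They apply to our orbifolds, which are quotients of smooth varieties by finite groups.

Logarithmic $k$-forms on a smooth $U$ are closed and map isomorphically onto $F^kH^k(U)$. A mixed Hodge structure has the Deligne splitting $\bigoplus I^{p,q}$, which splits both filtrations and is compatible with morphisms and tensor products. In $H^k(U)$ only $p,q\leq k$ occur.

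Let $\cL^k(U)$ be the space of logarithmic $k$-forms whose class lies in $I^{k,k}$. Then $\cL^k(U)\cong\mathrm{gr}^W_{2k}H^k(U)$. These spaces are preserved by pull-backs, and $\cL(U\times U')=\cL(U)\otimes\cL(U')$.

\begin{lemma}\label{sp}
The map $\sigma^*$ preserves the spaces $\cL$.
\end{lemma}

\begin{proof}
Let $X$ be the union of $U=\T_{g,n}$ and the open stratum $Z$ of a boundary divisor. Let $t$ be the coordinate on $\C$. Blow up $Z\times0$ in $X\times\C$ and remove the proper transforms of $Z\times\C$ and $X\times0$. The result is the union of $U\times\C^*$ and the smooth divisor $t=0$, which is the punctured normal bundle of $Z$.

In the coordinates $t$ and $q/t$ one sees that the specialization of a form $\alpha$ is $\mathrm{Res}_{t=0}(d\log t\wedge\alpha)$. Multiplication by $d\log t$ and the residue preserve logarithmic forms. Up to normalization, they induce morphisms of mixed Hodge structures of types $(1,1)$ and $(-1,-1)$. So they preserve $\cL$.
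\end{proof}

\subsection{Symbols}
Take a point of the zero section of $\oT_{g,n}$ over a curve with dual graph $\Gamma$. The branches of $\oT_{g,n}\setminus\T_{g,n}$ at this point have equations $q_e=0$, where $e$ runs over the edges and the legs of $\Gamma$. A logarithmic form is locally a polynomial in the odd variables $\theta_e=\theta(q_e)$ whose coefficients are holomorphic forms. Replace each coefficient by the value of its degree zero part at our point. We call the result the \emph{symbol} of the form at $\Gamma$.

The coefficients of the symbol of a $k$-form are its $k$-fold residues. They are constant along the strata of codimension $k$. Such a stratum is given by a stable graph and a set of legs, with $k$ edges and chosen legs in total.

\begin{lemma}\label{res}
The $k$-fold residues give an exact sequence
\[
0\to\cL^k(\T_{g,n})\to\bigoplus_{\mathrm{codim}\,Z=k}H^0(Z,\mathrm{or})\to\bigoplus_{\mathrm{codim}\,Z=k-1}H^2(Z,\mathrm{or}).
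\]
Here $Z$ runs over the normalized closed strata of $\oT_{g,n}$, $\mathrm{or}$ is the sign local system of the branches, and the last map is the Gysin map.
\end{lemma}

\begin{proof}
The Leray spectral sequence of $\T_{g,n}\subset\oT_{g,n}$ is a spectral sequence of mixed Hodge structures. It has $E_2^{p,q}=\bigoplus_{\mathrm{codim}\,Z=q}H^p(Z,\mathrm{or})(-q)$, and $d_2$ is the Gysin map. Each $Z$ is a vector bundle over a smooth compact orbifold, so $E_2^{p,q}$ is pure of weight $p+2q$. Hence the later differentials vanish, and $\mathrm{gr}^W_{2k}H^k$ is the kernel of $d_2$ on $E_2^{0,k}$.
\end{proof}

In particular, a form in $\cL$ is determined by its symbols. The same follows for products of the spaces $\T_{g,n}$ and $\C^*$.

\subsection{Construction of the forms}
Assume the $1/12$-axiom. Let $T_\Gamma$ be the contraction with $\omega$ at the vertices of $\Gamma$, with $[\Id+\theta_eG_-]$ at each edge $e$, and with $(\Id+\theta_iG_-)v_i$ at each leg $i$. These bivectors are even and symmetric, so no ordering or orientation of the edges is needed.

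\begin{lemma}
There is a unique $C_{g,n}\in\cL(\T_{g,n})\otimes(H^{\otimes n})^*$ whose symbol at each $\Gamma$ is $T_\Gamma$.
\end{lemma}

\begin{proof}
Setting $\theta_e=0$ for an edge $e$ turns $T_\Gamma$ into $T_{\Gamma/e}$. So the coefficients of the monomials of degree $k$ define an element of the middle term in Lemma~\ref{res}.

We compute its Gysin image on the stratum given by a graph $\Gamma$ and a set of legs $L$. This stratum has divisors of two kinds. The first are the one-edge degenerations of a vertex. The second are the zero sections at the legs $i\notin L$, with classes $-\psi_i$. So the image in $H^2(\oM_\Gamma)$ is a sum over the vertices of $\Gamma$. In each summand all edges and all legs in $L$ carry $G_-$, and the other vertices carry $\omega$. The chosen vertex carries the sum of its boundary divisors, with $[G_-]$ at the new node, minus the terms $\psi_iG_-$ for its legs $i\notin L$.

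Since $G_-^2=0$, we may also subtract the terms $\psi G_-$ for all other half-edges at this vertex. The class at the vertex then becomes the coefficient of $\theta$ in~\eqref{delta} for $k=1$ and $r_1=-\theta G_-$. It vanishes by the Main Lemma.
\end{proof}

\subsection{Verification of the axioms}
By Lemma~\ref{sp}, both sides of each axiom lie in $\cL$. So it suffices to compare symbols. The polynomials $T_\Gamma$ are equivariant and $Q$-invariant, and $dC_{g,n}=0$. This gives (Z1). The degree zero part of $C$ is $\omega$, which gives (Z5). The other axioms follow from the identity
\begin{equation}\label{add}
(\Id+\theta'G_-)(\Id+\theta''G_-)=\Id+(\theta'+\theta'')G_-.
\end{equation}

For (Z2), rescaling replaces $\theta_i$ by $\theta_i+\theta(\lambda)$.

For (Z4), the normal coordinate $q_e$ pulls back to a unit times $q'q''$, where $q'$ and $q''$ belong to the two new legs. So $\sigma^*$ replaces $\theta_e$ by $\theta'+\theta''$ in the symbols.

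For (Z3), note that $(\Id+\theta_{n+1}G_-)1=1$. The forgetful map extends to $\oT_{g,n+1}\to\oT_{g,n}$. If no component is contracted, each $q_e$ pulls back to a unit times $q_e$, and the symbols agree. A contracted component has two other special points, which belong to edges or legs $e'$ and $e''$. These merge into one $e$, and $q_e$ pulls back to a unit times $q_{e'}q_{e''}$. The contracted vertex, with $1$ inserted, is the scalar product. So the symbols agree by~\eqref{add}.

\subsection{The vertex-like property}
The horizontal spaces of a Chern connection are complex. So the horizontal part of a holomorphic $k$-form has type $(k,0)$. For $k>0$ its product with a $(p,p)$-form has no component of top degree, and the integrand vanishes identically.

The induced correlators in~\cite[Section~3.4]{lss} are sums over stable graphs, with $[G_-G_+]$ at the edges and the integrals of $C$ times $\psi$-classes at the vertices. Represent the $\psi$-classes by Chern forms. Then only the degree zero part $\omega$ of $C$ contributes, and we obtain the correlators of~\eqref{strata}.

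\subsection{Necessity of the $1/12$-axiom}
Let $C$ be any logarithmic Zwiebach invariants. Axioms (Z2) and (Z5) determine $C_{0,3}$. By (Z4), the degree zero part of $C_{1,1}(a)$ is $\str(a)$, and its $1$-form part has residue $\str(G_-\circ a)$ along the boundary divisor. By (Z2), the residue along the zero section is $\str(G_-(a))$.

The classes of these two divisors in $H^2(\oT_{1,1})$ are $12\psi_1$ and $-\psi_1$. Their sum weighted by the residues must vanish, and this is the $1/12$-axiom. \qed

\section{Proof of Theorem~\ref{th3}}

In this section we write $G$ for $G_-$. We first build an algebra without a scalar product and then make it cyclic.

\subsection{Square-zero extensions}
Let $B=\C[p,\nu]/(p^4,\nu p^2)$, where $p$ is even, $\nu$ is odd, $Qp=0$, and $Q\nu=p^2$. It has dimension $6$ and superdimension $2$.

For a dg $B$-module $N$ consider the algebra $B\oplus N$ with $N^2=0$. We call an odd operator $G$ on it \emph{admissible} if $G^2=[Q,G]=0$, $GB=0$, the component $N\to B$ is $B$-linear, and the component $N\to N$ has order at most $1$ over $B$.

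An admissible operator has order at most $2$, that is, $\langle v_1,v_2,v_3\rangle_G=0$. For one argument in $N$ this follows from the order condition. For two it follows from the $B$-linearity. For none or three, all terms vanish.

Our basic example is the $20$-dimensional algebra
\[
\A=B\oplus aB\oplus wB\oplus q\bar B,\qquad \bar B=B/(\nu,p^2).
\]
Here $a$ is odd, $w$ and $q$ are even, $Qa=q$, and $Qw=0$. The operator
\[
G(ab)=b\quad(b\in B),\qquad G(w\nu p^i)=qp^i\quad(i=0,1),
\]
which kills all other monomials, is admissible. The classes of $1,p,w,wp$ form a basis of the $Q$-cohomology.

\subsection{A Hodge decomposition}
We now enlarge $\A$ without changing its cohomology. Let $K$ be the $12$-dimensional $\C[p]$-module with even generators $e_2,e_3$, odd generators $o_2,o_3$, and relations $p^{j+1}e_j=p^jo_j=0$. Put
\[
\partial(p^io_j)=(j-i)p^ie_j,\qquad\partial(p^ie_j)=0,\qquad e=e_2+e_3.
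\]
The operator $\partial$ has order $1$ and rank $5$. Its image contains $e$ and $pe$, while $p^2e$ and $p^3e$ are independent modulo the image.

Make $\widehat K=K\oplus QK$ an acyclic dg $B$-module by $\nu\kappa=0$ and $\nu Q\kappa=p^2\kappa$ for $\kappa\in K$. Extend $\partial$ by $\partial Q=-Q\partial$. It has order $1$ over $B$.

Suppose that $G$ is admissible on $B\oplus N$. Let $s\colon N\to K$ be an even map of order at most $1$, extended by zero to $B$ and $\widehat K$, such that $sG=\partial s$. Then $G+\partial+[Q,s]$ is admissible on $B\oplus N\oplus\widehat K$. Indeed, $[Q,s]$ has order at most $1$, has square zero, and anticommutes with $Q$ and with $G+\partial$.

We apply this construction twice. First take $s(wb)=be$, with $s=0$ on $aB\oplus q\bar B$. For $i=0,1$ the new operator satisfies
\[
G(wp^i)=Qp^ie,\qquad G(w\nu p^i)=qp^i-p^{i+2}e.
\]
Then add a second copy $\widehat K'$. Take $s(\kappa)=\kappa'$ and $s(qp^i)=p^{i+2}e'$, with $s=0$ on $aB\oplus wB\oplus QK$. This map commutes with $p$, and $[s,\nu]$ is $B$-linear, so it has order at most $1$. The displayed formulas give $sG=\partial s$.

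We obtain an algebra $\tA=B\oplus\widetilde N$ of dimension $68$. The projection $\tA\to\A$ preserves the product, $Q$, and $G$, and is an isomorphism on $Q$-cohomology. Choose $\kappa_i\in K$ odd with $\partial\kappa_i=p^ie$ for $i=0,1$. Both $Q$ and $G$ kill the space
\[
V=\mathrm{span}(1,\ p,\ w+Q\kappa_0,\ wp+Q\kappa_1),
\]
which we identify with $\mathrm{span}(1,p,w,wp)\subset\A$. For $i=0,1$ the operator $QG$ acts by
\begin{gather*}
\kappa\mapsto Q\partial\kappa,\qquad \kappa'\mapsto Q\partial\kappa',\qquad a\nu p^i\mapsto p^{i+2},\\
w\nu p^i\mapsto-Qp^{i+2}e,\qquad ap^i\mapsto-Qp^{i+2}e'.
\end{gather*}
So there are $5+5+2+2+2=16$ homogeneous vectors with independent images under $QG$. Under $Q$ and $G$ they generate a $Q$-acyclic subspace of dimension $64$. It is complementary to $V$, so $\tA$ has a Hodge decomposition.

\subsection{The cyclic algebra}
Let $\epsilon\in\tA^*$ be the augmentation. Put
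\[
H(m)=\tA\oplus\C^m\oplus\tA^*,
\]
and give the summands weights $0,1,2$. The product is graded by weight. The algebra $\tA$ acts on $\tA^*$ by duality and on the even space $\C^m$ through $\epsilon$. The product of $v,v'\in\C^m$ is $(\sum_jv_jv'_j)\epsilon$. The integral is evaluation at $1$ on $\tA^*$ and zero on the other summands.

Extend $Q$, $G$, $G_+$ by zero to $\C^m$ and by the required adjointness to $\tA^*$. Then $Q$ is a derivation, and we have a Hodge decomposition with $H_0=V\oplus\C^m\oplus V^*$.

The order condition for $G$ is the vanishing of $\int\langle v_1,v_2,v_3\rangle_Gv_4$. This expression is symmetric in all four arguments, because $G^*=G$, and it can be non-zero only in total weight $2$. If $v_4\in\tA^*$, it vanishes by the order condition in $\tA$. If $v_3,v_4\in\C^m$, its vanishing amounts to
\[
\epsilon G(v_1v_2)=\epsilon G(v_1)\epsilon(v_2)+\epsilon(v_1)\epsilon G(v_2).
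\]
This holds because $\epsilon G$ is the coefficient of $a$. So $H(m)$ is a cyclic dGBV algebra.

Both sides of the $1/12$-axiom vanish on elements of positive weight and on even elements. For $v\in\widetilde N$, the operator $G\circ v$ kills $\widetilde N$ and acts on $\tA/\widetilde N=B$ as multiplication by $G(v)$. So $\str_{\tA}(G\circ v)=2\epsilon G(v)$. For $v=\nu p^i$ both sides of this equality vanish, since $G\circ v$ has no diagonal blocks with respect to the summands $B,aB,wB,q\bar B,K,QK,K',QK'$.

The space $\tA^*$ contributes the same supertrace as $\tA$, and $\C^m$ contributes zero. The superdimension of $H(m)$ is $8+m$. Thus for $v\in\tA$
\[
\str(G\circ v)=4\,\epsilon G(v),\qquad\str(G(v))=(8+m)\,\epsilon G(v).
\]
Since $\epsilon G(a)=1$, conditions (a) and (b) are equivalent. Theorem~\ref{th1} gives (b)$\Rightarrow$(c), and Getzler's relation~\cite{g2} gives (c)$\Rightarrow$(d). It remains to prove (d)$\Rightarrow$(a).

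\subsection{The genus zero theory}
For every $m$, formula~\eqref{strata} defines a genus zero CohFT. Its potential is the sum over trivalent trees, that is, the Barannikov-Kontsevich potential~\cite{ls}. Let $\circ$ be the corresponding product and $\nabla$ the flat connection on $H_0$.

For $t\in H_0$ define a formal series $\gamma$ by $\gamma=t+\frac12P(\gamma^2)$. Summing over trees gives
\[
\sum_n\frac1{n!}\langle\tau_k(v)\tau_0(t)^n\rangle_0=\int\frac{v\,\gamma^{k+2}}{(k+2)!}.
\]
So $J=\Pi_0e^{\gamma/z}$ is the usual $J$-function. The topological recursion relation gives
\begin{equation}\label{qde}
z\nabla^2J(U,U')=dJ(U\circ U').
\end{equation}

We have $G\gamma=0$, and hence $G(\gamma^n)=\binom n2\gamma^{n-2}G(\gamma^2)$. By~\eqref{P}, $Q\gamma=P(\gamma Q\gamma)-\frac12G(\gamma^2)$. Induction on the order in $t$ gives $Q\gamma=-\frac12G(\gamma^2)$. Thus $e^{\gamma/z}$ is closed under $Q+zG$, and it is cohomologous to $J$.

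From now on let $t\in V$. Then $\gamma\in\tA$, so $V$ is closed under $\circ$. We can compute $J$ in $\A$ modulo the image of $Q+zG$. There we have the $\C[p]$-linear relations
\[
p^2\equiv0,\qquad q\equiv-z,\qquad wp^2\equiv z^2,
\]
and $1,p,w,wp$ remain independent.

The image of $\gamma$ in $\A$ is even and $G$-closed, so it is a polynomial in $p,q,w$. Let $u,x,f',y'$ be its coefficients at $1,p,w,wp$. The relations give
\[
J\equiv e^{(u+xp)/z}\bigl(zb_1+b_0+(f'+y'p)w/z\bigr),
\]
where $b_0,b_1\in\mathrm{span}(1,p)$ do not depend on $z$. Since $J=1+O(1/z)$, we get $b_1=0$ and $b_0=1-xy'$. Put $f=f'/b_0$ and $y=y'/b_0$. Then $u,x,f,y$ are formal coordinates on $V$, $u=\epsilon(\gamma)$, and
\[
J=\frac{I}{1+xy},\qquad I\equiv e^{(u+xp)/z}\bigl(1+(f+yp)w/z\bigr).
\]
The series $I$ satisfies
\[
\partial_f^2I=0,\qquad z\partial_x\partial_fI=\partial_yI,\qquad z\partial_x^2I=(f+yz\partial_x)(1-f\partial_f-y\partial_y)I.
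\]

By~\eqref{qde} and the string equation, the operators $z\partial$ preserve the free module with basis $z\partial J$, and act on it modulo $z$ as multiplications by $\partial$. So for $X=\partial_x$, $W=\partial_f$, $Y=\partial_y$ we get $W^2=0$, $X\circ W=Y$, and $X^2=-(f+yX)\circ(fW+yY)$. It follows that $X\circ Y=W\circ Y=Y^2=0$ and
\begin{equation}\label{prod}
X^2=-f^2W-2fyY.
\end{equation}

The $w$-component of $J$ is $z^{-1}e^{u/z}f/(1+xy)$. Put $\ell=\log f-\log(1+xy)$. Substituting this component in~\eqref{qde}, we obtain
\begin{align}
du(U\circ U')&=du(U)\,du(U'),\label{w1}\\
d\ell(U\circ U')&=\nabla^2u(U,U')+du(U)\,d\ell(U')+du(U')\,d\ell(U).\label{w2}
\end{align}

\subsection{Getzler's equation}
Let $c(\cdot,\cdot,\cdot)$ be the covariant derivative of the product. It is symmetric. For a vector $Z$ put $c_3=c(Z,Z,Z)$ and $c_4=(\nabla_Zc)(Z,Z,Z)$. Let $\beta(U)=\mathrm{tr}(U\circ{})$. Getzler's equation for the genus one potential $F_1$, in the form of~\cite[Section~6]{dz}, is
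\begin{equation}\label{getz}
\G_Z(F_1)+\tfrac16\nabla\beta(Z,c_3)+\tfrac1{24}\beta(c_4)-\tfrac14\mathrm{tr}\bigl(c(Z,Z,\cdot)^2\bigr)=0
\end{equation}
for all $Z$, where
\[
\G_Z(F)=3\nabla^2F(Z^2,Z^2)-4\nabla^2F(Z,Z^3)+dF\bigl(2Z\circ c_3-c(Z,Z,Z^2)\bigr).
\]
We consider it at the points of $V$, for $Z$ tangent to $V$ with $du(Z)=0$. Then it involves only the restriction of $F_1$ to $V$.

\begin{lemma}\label{mdep}
For such $Z$, equation~\eqref{getz} has the form
\[
\G_Z\bigl(F_1+\tfrac m{24}\ell\bigr)+\Theta(Z)=0,
\]
where $\Theta$ does not depend on $m$.
\end{lemma}

\begin{proof}
The product is given by the second derivatives of $\frac12\Pi_0(\gamma^2)$, and $P\C^m=0$. So multiplication by $U\in V$ preserves the weights, does not depend on $m$ on $V\oplus V^*$, and is the scalar $du(U)$ on $\C^m$. We must therefore prove that
\begin{equation}\label{need}
\G_Z(\ell)=4\nabla^2u(Z,c_3)+du(c_4)-6\mu^2,\qquad\mu=\nabla^2u(Z,Z).
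\end{equation}

Put $\rho=\nabla^2u(Z,Z^2)$ and $\tau=\nabla^3u(Z,Z,Z^2)$. Differentiating~\eqref{w1} once and twice along $Z$ gives
\[
du(c_3)=-\rho,\qquad du(c_4)=2\mu^2-\tau-2\nabla^2u(Z,c_3).
\]
From~\eqref{w2} and its derivative we get $d\ell(Z^2)=\mu$ and
\begin{align*}
\nabla^2\ell(Z^2,Z^2)+d\ell(c(Z,Z,Z^2))&=\tau+2\rho\,d\ell(Z),\\
\nabla^2\ell(Z,Z^3)+d\ell(c(Z,Z,Z^2))&=\tau+\mu^2+\rho\,d\ell(Z),\\
d\ell(Z\circ c_3)&=\nabla^2u(Z,c_3)-\rho\,d\ell(Z).
\end{align*}
Add these three lines with coefficients $3,-4,2$. We see that both sides of~\eqref{need} equal $2\nabla^2u(Z,c_3)-\tau-4\mu^2$.
\end{proof}

\subsection{The obstruction}
Suppose that~\eqref{getz} has a formal solution for some $m\neq40$. It also has one for $m=40$. Subtract the two equations. By Lemma~\ref{mdep}, there is a power series $F(u,x,f,y)$ such that
\begin{equation}\label{contr}
\G_Z(F)=\G_Z(\log f)\qquad\text{whenever } du(Z)=0.
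\end{equation}

For any vector field $Z$ we have $\nabla_U(Z^2)=c(U,Z,Z)+2Z\circ\nabla_UZ$ and $\nabla_Z(Z^3)=c(Z,Z,Z^2)+Z\circ c_3+3Z^2\circ\nabla_ZZ$. Hence (cf.~\cite{liu})
\[
\G_Z(F)=3Z^2(Z^2F)-4Z(Z^3F)+6(Z\circ[Z,Z^2])F,
\]
where the powers are taken with respect to $\circ$ and vector fields act as derivations.

Take $Z=X+\lambda W$ with $\lambda\in\C$. By~\eqref{prod},
\[
Z^2=-f^2W+2(\lambda-fy)Y,\qquad Z^3=-f^2Y,\qquad Z\circ[Z,Z^2]=-2\lambda fY.
\]
So on the hyperplane $y=0$ we have
\[
\G_Z(F)=3f^2(f^2F_f)_f+4f^2F_{xy}-8\lambda(f^2F_y)_f+12\lambda^2F_{yy}.
\]
In particular, $\G_Z(\log f)=3f^2$ there.

The coefficient of $\lambda$ in~\eqref{contr} gives $(f^2F_y)_f=0$. Since $F$ is a power series, $F_y$ vanishes on $y=0$, and so does $F_{xy}$. The constant term in $\lambda$ now gives $(f^2F_f)_f=1$, which fails at $f=0$. This contradiction proves (d)$\Rightarrow$(a) and completes the proof of Theorem~\ref{th3}. \qed

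\end{document}
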